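# Tame topology for Berkovich spaces over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Berkovich analytification of a scheme of finite type over $\mathbb Z$ is locally contractible and, when the scheme is separated, has the homotopy type of a finite simplicial complex. This extends theorems of Hrushovski and Loeser from one valued field to all places at once. The uniformity in the prime comes from separated bases.

## 1 Introduction

Analytic spaces over $\mathbb Z$ were defined in the book [B90], and their theory was developed in [P] and [LP]. Such a space joins complex, $p$-adic and trivially valued spaces into one locally compact object. Over a single non-archimedean field, Berkovich proved that smooth spaces are locally contractible [B99]. Hrushovski and Loeser proved that the analytification of any quasi-projective variety is locally contractible and has finite homotopy type [HL]. Over $\mathbb Z$, Lemanissier and Poineau established local path-connectedness [LP]. To our knowledge this is the strongest general result, and it has remained open whether the theorems of [HL] hold over $\mathbb Z$. We prove that they do.

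**Theorem 4.3.** *Let $X$ be a scheme locally of finite type over $\mathbb Z$. Every point of $X^{\mathrm{an}}$ has a basis of contractible open neighbourhoods.*

No smoothness or flatness is assumed, and schemes over the ring of integers of a number field are included. In the next statement, $X_0$ is the fibre of $X^{\mathrm{an}}$ over the trivial absolute value. The sets $X_\infty$ and $X_p$ are the parts over the closed archimedean and $p$-adic branches of $(\operatorname{Spec}\mathbb Z)^{\mathrm{an}}$.

**Theorem 4.4.** *Let $X$ be separated and of finite type over $\mathbb Z$. Then $X^{\mathrm{an}}$ is an absolute neighbourhood retract with the homotopy type of a finite simplicial complex. The inclusion $X_0\subseteq X_\infty$ is a homotopy equivalence, and so is $\bigcup_{p\mid N}X_p\subseteq X^{\mathrm{an}}$ for all sufficiently divisible $N$.*

These results do not follow by applying [HL] to each fibre. A neighbourhood of the trivial absolute value contains all but finitely many branches in full. One therefore needs a single homotopy that is continuous across infinitely many primes and carries points from characteristic $p$ to characteristic $0$.

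**Theorem 3.2.** *Let $X=\operatorname{Spec}A$ be of finite type over $\mathbb Z$, let $G$ be a finite group acting on $A$, and let $E\subseteq A$ be finite. For some $N\ge2$ there is a $G$-equivariant homotopy of $\bigcup_{p\nmid N}X_p$, from the identity to a map into $X_0$, which preserves $|f|$ for $f\in E$ and maps $X_0$ and each $X_p$ into themselves.*

The idea behind this theorem is taken from the work of Ealy, Haskell and Simon on residue field domination [EHS], which builds on [HHM, Chapter 12]. They show that what domination needs from the base field is a separated basis: such a basis stays separated over any field that is suitably independent, and it then determines the valuation on the compositum. We take the base to be a small function field, and the independent field to be an ultraproduct of function fields of varying characteristic. It follows that finitely many functions distinguish the sheets of a cover at all primes simultaneously. These functions let us transport a skeleton from one prime to another.

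Several other ideas have precedents. The induction by curve fibrations and finite covers of the base follows [HL, Chapter 11]. Proposition 2.4 is a version, uniform in the characteristic, of Ducros's theorem on separating extensions of Gauss valuations [D]. The degree bound in Proposition 2.3 goes back to [DS]. Spaces like $X_\infty$, now called hybrid, were studied cohomologically in [B09] and through logarithmic limits in [J] and [BJ]. O-minimality was applied to logarithmic limits in [A]. We treat analytifications of schemes only, and make no claim about other analytic spaces over $\mathbb Z$.

The rest of the Introduction fixes notation and states the results we quote. Section 2 contains the argument with separated bases. Section 3 constructs homotopies, first for almost all primes together and then near the ends of a single branch. Section 4 deduces the main theorems, using one lemma whose proof is given in the appendix.

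### 1.1 Notation

Let $A$ be a finitely generated ring and $X=\operatorname{Spec}A$. Then $X^{\mathrm{an}}$ is the set of multiplicative seminorms $f\mapsto|f(x)|$ on $A$, with the topology of pointwise convergence. It is metrizable, since $A$ is countable. For general $X$ one glues. We write $\mathcal H(x)$ for the completed residue field of $x$, and $x^\varepsilon$ for the $\varepsilon$th power of $x$.

We sort points by their restriction to $\mathbb Z$, using Ostrowski's theorem.

- $X_0$ is the analytification of $X_{\mathbb Q}$ for the trivial absolute value.
- $X_{\bar p}=\{|p|=0\}$ is the analytification of $X_{\mathbb F_p}$ for the trivial absolute value.
- $X_\infty=X_0\cup\{|2|>1\}$ and $X_p=X_0\cup\{|p|<1\}$ are the *branches*.

The branches are closed, and any two meet in $X_0$. The map $(v,\varepsilon)\mapsto v^\varepsilon$ gives homeomorphisms
$$
(X(\mathbb C)/\text{conjugation})\times(0,1]\cong\{|2|>1\},\qquad (X_{\mathbb Q_p})^{\mathrm{an}}\times(0,\infty)\cong\{0<|p|<1\}. \tag{1}
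$$
For $N\geq 2$ put $X^{[N]}=\{|N|=1\}=\bigcup_{p\nmid N}X_p$. All its points are ultrametric.

For finite $E\subseteq A$, let $\tau_E(x)=(|f(x)|)_{f\in E}$. A homotopy *preserves* $E$ if $\tau_E$ is constant along its tracks. If $E$ generates $A$, then $\tau_E$ is proper.

Valuations are written multiplicatively, and $k_C$ is the residue field of $C$. A *large field* is a complete algebraically closed non-archimedean field $L$ with $|L|=\mathbb R_{\ge0}$. Any two complete non-archimedean extensions of a valued field embed over it in a common large field. For $a\in L$ and $r\ge0$, the seminorm $\eta_{a,r}$ on $L[z]$ sends $\sum c_i(z-a)^i$ to $\max|c_i|r^i$.

### 1.2 Valued fields

**Fact 1.1** (see [HHM, Chapter 7]). *The theory of algebraically closed non-trivially valued fields eliminates quantifiers in the language with a field sort and a value sort. Thus a formula in field variables $u$ and value variables $\lambda$ is equivalent, in all characteristics at once, to a Boolean combination of inequalities between monomials in the $\lambda_i$ and finitely many $|c(u)|$, with $c\in\mathbb Z[u]$.*

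**Fact 1.2** (Newton polygons). *Over an ultrametric field, the absolute values of the roots of a monic polynomial, in increasing order, are continuous functions of the absolute values of its coefficients. These functions depend only on the degree.*

In particular, suppose $f$ satisfies a monic equation whose coefficients have constant absolute value along a path. Then $|f|$ takes finitely many values on the path, so it is constant.

**Fact 1.3** ([B93, §6.3], [L]). *If $L$ is large and $|n!|=1$, then every finite étale cover of degree $n$ of a closed disc over $L$ is split.*

**Fact 1.4** ([HL, Theorems 11.1.1, 14.2.1 and 14.4.1]). *Let $V$ be the analytification of an affine variety over a complete non-archimedean field, possibly trivially valued.*

1. *For each finite set $E$ of regular functions, there is a strong deformation retraction $h$ of $V$ onto a subspace $\Sigma$, preserving $E$ and satisfying $h_1h_t=h_1$. Moreover $\Sigma$ is homeomorphic to a real semialgebraic set on which $\tau_E$ is semialgebraic.*
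2. *Every point of $V$ has a basis of contractible open neighbourhoods, each of which is a union of fibres of some $\tau_E$.*

In [HL], $\Sigma$ is a piecewise linear set modulo a finite Galois group, which gives the last assertion of (1). The neighbourhoods in (2) are inverse images of piecewise linear stars under $h_1$. They have the stated form because $h_1$ is definable and quantifiers can be eliminated.

### 1.3 Retracts and triangulations

We write ANR for absolute neighbourhood retract, within the class of separable metrizable spaces. A *$\delta$-homotopy* is one whose tracks have diameter less than $\delta$. Unattributed parts of the next fact are standard; see [Hu].

**Fact 1.5.**

1. *Finite polyhedra and open subsets of ANRs are ANRs. Being an ANR is a local property. The union of two closed ANRs meeting in an ANR is an ANR.*
2. [Han] *A compact metric space is an ANR if, for every $\delta>0$, its identity map is $\delta$-homotopic to a map factoring through an ANR.*
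3. [KL] *Let $Z'\subseteq Z$ be closed and a strong deformation retract of a neighbourhood. If $Z'$ and $Z\setminus Z'$ are ANRs, then so is $Z$.*
4. *Let $Z$ be a compact ANR and $Z'\subseteq Z$ closed. A $\delta$-homotopy $Z'\times[0,1]\to Z$ starting at the inclusion extends to a $\delta$-homotopy of $Z$ starting at the identity.*
5. *If $Z'\subseteq Z$ is a closed inclusion of ANRs and a weak homotopy equivalence, then $Z'$ is a strong deformation retract of $Z$.*
6. [We] *A compact ANR has the homotopy type of a finite simplicial complex.*

From now on, *definable* refers to the real exponential field, which is o-minimal [Wi].

**Fact 1.6** ([C, Theorem 4.5]). *Let $\ell$ be a continuous definable function on a compact definable set, and let $\Theta$ be a definable subset. There is a finite triangulation in which $\ell$ is affine on each simplex and $\Theta$ is a union of open simplices.*

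## 2 Separated bases

In this section we show that the points of a curve lying above a finite tree can be distinguished by functions chosen independently of the valued field. The first lemma is the form we need of the lifting of separated bases in [EHS, Lemma 2.6 and Proposition 2.7].

**Definition 2.1.** Nonzero elements $\ell_1,\dots,\ell_e$ of a valued extension of $C$ are *separated over $C$* if $|\sum c_j\ell_j|=\max|c_j\ell_j|$ for all $c_j\in C$.

**Lemma 2.2.** *Let $C\subseteq C',M$ be subfields of a valued field, and let $\ell_1,\dots,\ell_e$ be a basis of $C'$ over $C$. Suppose there are $b_j\in M$ with $|b_j|=|\ell_j|$ such that the residues of the $\ell_j/b_j$ are linearly independent over $k_M$. Then the basis is separated over $M$, and $C'\otimes_CM$ is a field.*

*Proof.* Take $c_j\in M$, not all zero, and divide $\sum c_j\ell_j$ by a $c_jb_j$ of largest absolute value. The residue of the result is a non-trivial $k_M$-linear combination of the residues of the $\ell_j/b_j$, so it is nonzero. Thus the basis is separated over $M$. Hence $C'\otimes_CM$ embeds in the compositum, and a finite-dimensional domain over a field is a field. $\square$

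We apply this to an ultraproduct. Let $L_i$ be large fields with $|n!|=1$, let $\alpha_i\in L_i$ and $r_i>0$, and put $M_i=\mathcal H(\eta_{\alpha_i,r_i})$. Let $L$, $M$, $\alpha$ and $r$ be the ultraproducts of these data. Then $M$ is henselian and contains $L(z)$.

**Proposition 2.3.** *Let $C_0\subseteq L$ be an algebraically closed subfield containing $\alpha$, and let $C$ be the henselization of $C_0(z)$ in $M$. Every extension $C'$ of $C$ of degree dividing $n!$ has a basis that is separated over $M$. In particular, $C'\otimes_CM$ is a field.*

*Proof.* Embed $C'$ in an algebraic closure of $M$. The degree $e=[C':C]$ is not divisible by the residue characteristic. By Ostrowski's lemma, $e$ is the product of the ramification index and the residue degree, and the residue extension is separable. Write $k_0$ for the residue field of $C_0$. On $C_0[z]$ we have $|\sum c_j(z-\alpha)^j|=\max|c_j|r^j$.

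Suppose first that $r=|b|$ with $b\in C_0$, and let $t=(t_i)$ be the residue of $(z-\alpha)/b$. Then $k_C=k_0(t)$ and $k_{M_i}=k_{L_i}(t_i)$. The value group of $C$ is divisible, so $[k_{C'}:k_C]=e$.

*Claim.* $k_C$ is algebraically closed in $k_M$.

*Proof of Claim.* Let $f=(f_i)\in k_M$ be algebraic over $k_0(t)$. After multiplying by a nonzero polynomial, we may assume that $f$ is integral over $k_0[t]$. For almost all $i$, the element $f_i$ then satisfies a monic equation over $k_{L_i}[t_i]$ whose coefficients have bounded degree. So $f_i$ is a polynomial of bounded degree, and $f\in k_L[t]$. Since $k_0$ is algebraically closed, $k_0(t)$ is algebraically closed in $k_L(t)$. Hence $f\in k_0(t)$. $\square$ (Claim)

By the Claim, the minimal polynomial of a primitive element of $k_{C'}/k_C$ remains irreducible over $k_M$. If $\omega\in C'$ lifts that element, Lemma 2.2 applies to $1,\omega,\dots,\omega^{e-1}$ with $b_j=1$.

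Suppose now that $r\notin|C_0^\times|$. Then $k_C=k_0$ and $|C^\times|=|C_0^\times|\,r^{\mathbb Z}$. So $C'/C$ is totally ramified. As $|C_0^\times|$ is divisible, $|C'^\times|=|C_0^\times|\,r^{\mathbb Z/e}$. Choose $\omega\in C'$ with $|\omega|^e=r$, and scale it by an element of $C_0$ so that $\omega^e/(z-\alpha)$ has residue $1$. The elements $1,\omega,\dots,\omega^{e-1}$ form a basis, since their absolute values lie in distinct cosets of $|C^\times|$.

Choose $b\in L$ with $|b|^e=r$. The residue of $\omega/b$ is an $e$th root of the residue $t=(t_i)$ of $(z-\alpha)/b^e$. Again $k_{M_i}=k_{L_i}(t_i)$, so $T^e-t$ is irreducible over $k_M$ by Łoś's theorem. Lemma 2.2 applies, with the powers of $b$ as the $b_j$. $\square$

Now fix $m\ge1$, a polynomial $P(z,y)$ that is monic of degree $n$ in $y$, and a non-constant monic polynomial $\Phi(z)$. Their remaining coefficients are indeterminates, listed in a tuple $u$. When $u$ is specialized in a large field $L$, put
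$$
B_u=L[z,y_1,\dots,y_m]\big/\big(P_u(z,y_1),\dots,P_u(z,y_m)\big).
$$
Let $Y_u$ be the space of multiplicative seminorms on $B_u$ that extend the absolute value of $L$. It lies over the $z$-line with finite fibres. We are interested in its points above the tree
$$
T_u=\{\eta_{\alpha,r}:\Phi_u(\alpha)=0,\ r\ge0\}.
$$
Call $(L,u)$ *admissible* if $|n!|=1$ and the discriminant of $P_u$ is a nonzero element of $L[z]$.

**Proposition 2.4.** *There are a monic $Q\in\mathbb Z[u][w]$ and an integer $D$ with the following property. Let $(L,u)$ be admissible, and let $\xi\ne\xi'$ be points of $Y_u$ above the same point of $T_u$. Then $|g(\xi)|\ne|g(\xi')|$ for some $g\in L[z,y_1,\dots,y_m]$ of degree at most $D$ whose nonzero coefficients are roots of $Q_u$.*

*Proof.* Suppose not. The pairs $i=(Q,D)$ are directed by divisibility and size. For each $i$ choose a counterexample $(L_i,u_i)$ and $\eta_i=\eta_{\alpha_i,r_i}$, and take an ultrafilter containing all final segments. Write $L,u,\alpha$ for the ultraproducts. Let $C_0\subseteq L$ be the algebraic closure of the field generated by $u$. It contains $\alpha$.

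It suffices to find finitely many $g\in C_0[z,y_1,\dots,y_m]$ whose representatives distinguish the points above $\eta_i$ for almost all $i$. Indeed, after scaling these $g$ by nonzero constants, their coefficients are integral over the image of $\mathbb Z[u]$. They are therefore roots of a single $Q_u$, contradicting the choice of almost all the counterexamples.

If $r_i=0$ for almost all $i$, take the polynomials $y_j-\beta$, where $\beta$ runs over the roots of $P_u(\alpha,y)$.

Otherwise, use the fields $M_i$, $M$ and $C$ of Proposition 2.3. Let $B$ be defined like $B_u$, but over $C_0$. Then
$$
B\otimes_{C_0[z]}C=\prod_jC_j,
$$
where each $C_j$ is a subfield of a splitting field of $P_u$ and so has degree dividing $n!$. Since $C$ is the henselization of $C_0(z)$, the factors $C_j$ induce pairwise distinct valuations on $B$. For each pair of factors choose $g\in B$ that has different absolute values in the two.

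By Proposition 2.3, each $C_j\otimes_CM$ is a field. The product of these fields is the ultraproduct of the algebras $B_{u_i}\otimes_{L_i[z]}M_i$. So for almost all $i$, the $i$th algebra is a product of fields $M_{ij}$, where $(M_{ij})_i$ has ultraproduct $C_j\otimes_CM$. This identification respects the valuations, because $M$ is henselian. The $M_{ij}$ correspond to the points of $Y_{u_i}$ above $\eta_i$. By Łoś's theorem, the chosen $g$ distinguish these points. $\square$

The values taken by such functions above the tree are determined by finitely many real numbers.

**Lemma 2.5.** *Let $g_1,\dots,g_l\in\mathbb Z[w][z,y_1,\dots,y_m]$, where $w$ is a tuple of further parameters. For $u,w$ in a large field $L$, put*
$$
\Lambda(u,w)=\{(|g_1(\xi)|,\dots,|g_l(\xi)|):\xi\in Y_u\text{ lies above }T_u\}.
$$
*There are finitely many $c\in\mathbb Z[u,w]$ such that $\Lambda(u,w)$ depends only on the real numbers $|c(u,w)|$, and not otherwise on $L$, $u$ or $w$.*

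*Proof.* Given $\eta_{\alpha,r}$, choose a large $L'\supseteq L$ and $z'\in L'$ inducing it. The points above $\eta_{\alpha,r}$ are those induced by tuples $(z',y'_1,\dots,y'_m)$ with $P_u(z',y'_j)=0$.

By Fact 1.1, the existence of such a tuple with $|g_i|=\lambda_i$ for all $i$ is a quantifier-free condition on $u,w,z',\lambda$. It involves $z'$ only through finitely many terms $|c(u,w,z')|$. Each of these equals $\max_i|c_i(u,w,\alpha)|r^i$, where the $c_i$ are the Taylor coefficients of $c$ in $z$. The condition is thus expressed by a fixed formula in $u,w,\alpha,r,\lambda$. Quantify over $r$ and the roots $\alpha$ of $\Phi_u$, and apply Fact 1.1 again. $\square$

## 3 Preliminary retraction results

We first retract a family of curves onto the part lying above its trees. Let $R$ be a finitely generated ring and let $N\geq 2$ be a multiple of $n!$. Let $P\in R[z][y]$ be monic of degree $n$, with discriminant $\Delta$. Let $\Phi\in R[z]$ be a non-constant monic multiple of $\Delta$. Put
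$$
B=R[z,y_1,\dots,y_m]\big/\big(P(z,y_1),\dots,P(z,y_m)\big),\qquad S=(\operatorname{Spec}R)^{[N]},\qquad Y=(\operatorname{Spec}B)^{[N]}.
$$
A homomorphism $\sigma$ from $R$ to a large field with $|N|=1$ gives an admissible specialization. We write $Y_\sigma$ and $T_\sigma$ for the resulting curve and tree. Let $Y_T\subseteq Y$ consist of the images of all points of all $Y_\sigma$ that lie above $T_\sigma$.

**Proposition 3.1.** *There is a strong deformation retraction $H$ of $Y$ onto $Y_T$ which does not change the image of a point in $S$ and preserves every monic divisor of $\Phi$. It commutes with permutations of the $y_j$ and with automorphisms of $R$ fixing $P$ and $\Phi$.*

*Moreover, if $x\in Y_T$ is induced by a homomorphism $B\to L$ extending $\sigma$, then $x$ is the image of a point of $Y_\sigma$ above $T_\sigma$.*

*Proof.* For $x\in Y$, let $\rho(x)$ be the distance from $z(x)$ to the nearest root of $\Phi$. By Fact 1.2 applied to $\Phi(z+T)$, the function $\rho$ is continuous. If $\rho(x)=0$, put $H(x,t)=x$.

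Suppose $\rho(x)>0$, so that $\Delta(x)\neq0$. As $B[1/\Delta]$ is étale over $R[z]$, the substitution $z\mapsto z+T$ extends uniquely to a homomorphism
$$
B[1/\Delta]\to B[1/\Delta][[T]],\qquad f\mapsto\sum_i(\partial_if)T^i,\qquad \partial_0f=f.
$$
Represent $x$ by a map $B\to L$ extending some $\sigma$, and let $a$ be the image of $z$. By Fact 1.3, the series $f_x=\sum\partial_if(x)T^i$ converges for $|T|<\rho(x)$.

Let $\nu$ bound the degrees in $z$ of the coefficients of the characteristic polynomial of $f$ over $R[z]$. If $f_x\neq0$, then $f_x$ divides the last nonzero coefficient of the specialized characteristic polynomial. So $f_x$ has at most $\nu$ zeros. Its supremum norm on $|T|\le t\rho(x)$, for $t<1$, is therefore
$$
|f(H(x,t))|:=\max_{i\le\nu}|\partial_if(x)|\,(t\rho(x))^i. \tag{2}
$$
This defines a multiplicative seminorm for $t<1$, and for $t=1$ by passing to the limit. The same construction on the algebra of $Y_\sigma$ shows that $H(x,\cdot)$ is the image of a path in $Y_\sigma$ lying above $t\mapsto\eta_{a,t\rho(x)}$. The assertions about $S$, divisors of $\Phi$ and equivariance follow.

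Formula (2) is continuous where $\rho>0$. For $f\in R[z]$ it holds, and is continuous, on all of $Y\times[0,1]$. Now let $f\in B$ and $\rho(x_0)=0$. Consider the absolute values of the $n^m$ roots of the characteristic polynomial of $f$ at $H(x,t)$. By Fact 1.2 they are continuous in $(x,t)$, and at $x_0$ they do not depend on $t$. Given $\delta>0$, each therefore varies by less than $\delta$ with $t$ when $x$ is near $x_0$. The continuous function $t\mapsto|f(H(x,t))|$ always equals one of them, so it varies by less than $n^m\delta$. As $H(x,0)=x$, this proves continuity at $x_0$.

The endpoint $\eta_{a,\rho(x)}$ equals $\eta_{\alpha,\rho(x)}$ for a nearest root $\alpha$. Hence $H(x,1)$ is the image of a point of $Y_\sigma$ above $T_\sigma$. This also holds when $\rho(x)=0$.

It remains to see that $H$ fixes $Y_T$, which will also give the last assertion. Let $\xi\in Y_\sigma$ lie above $\eta_{\alpha,r}\in T_\sigma$. Represent $\xi$ by a point over a large field $L'\supseteq L$, with $z$-coordinate $a$. Then $\rho=r$, and $\eta_{a,tr}$ restricts to $\eta_{\alpha,r}$ on $L[z]$ for every $t$. The path constructed over $L'$ thus projects into a finite fibre of $Y_\sigma$, so its projection is constant. $\square$

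In particular $Y_T$ is closed. We now use Section 2 to move $Y_T$ along a homotopy of the base.

**Theorem 3.2.** *Let $X=\operatorname{Spec}A$ be of finite type over $\mathbb Z$, let $G$ be a finite group acting on $A$, and let $E\subseteq A$ be finite. For some $N\ge2$ there is a $G$-equivariant homotopy of $X^{[N]}$, from the identity to a map into $X_0$, which preserves $E$ and maps $X_0$ and each $X_p$ into themselves.*

*Proof.* We may replace $N$ by a multiple at any point, and replace $A$ by the reduction of $A[1/N]$. If $A_{\mathbb Q}=0$, then $X^{[N]}$ is empty for suitable $N$. Otherwise we use induction on $d=\dim A_{\mathbb Q}$.

If $d=0$, we may assume that $A$ is a product of rings $\mathcal O_F[1/N]$, for number fields $F$, and that every component of every element of $E$ is zero or a unit. A point of $X^{[N]}$ outside $X_0$ is determined by a maximal ideal $\mathfrak p$, of residue characteristic $p$, and the number $|p|\in[0,1)$. At time $t$, replace $|p|$ by $\max(|p|,t)$, the value $1$ giving the trivial absolute value. Leave $X_0$ fixed.

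To check continuity, let $f$ be a nonzero element of one factor. The set where $|f|<1$ is a finite union of open branches, on each of which $|f|$ is a fixed power of $|p|$. At a point where $|f|=1$, continuity holds because $|f|$ does not decrease along tracks and is at most $1$. The other requirements are clear.

Let $d\ge1$. Apply Noether normalization to $A_{\mathbb Q}^G$. After enlarging $N$, the ring $A$ is finite over $A_0=\mathbb Z[1/N][x_1,\dots,x_d]$, on which $G$ acts trivially. Choose generators $y_1,\dots,y_m$ of $A$ over $A_0$ that are permuted by $G$, and a monic polynomial over $A_0$ vanishing on all of them. Its squarefree part $P$ is monic, has nonzero discriminant $\Delta$, and has coefficients in $A_0$ once $N$ is enlarged. Since $A$ is reduced, it is a quotient of
$$
B_0=A_0[y_1,\dots,y_m]\big/\big(P(y_1),\dots,P(y_m)\big).
$$

It suffices to find a $\operatorname{Sym}(m)$-equivariant homotopy for $B_0$ that preserves lifts of $E$ and generators of the kernel of $B_0\to A$. By Fact 1.2, it is enough to preserve the coefficients of their characteristic polynomials over $A_0$.

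Make a linear change of variables and enlarge $N$ so that $\Delta$ and each nonzero one of these coefficients is a unit times a polynomial $W$ that is monic in $z=x_d$. Arrange also that $(\deg P)!$ divides $N$. Let $\Phi$ be the product of $z$ and all the $W$, and put $R_0=\mathbb Z[1/N][x_1,\dots,x_{d-1}]$.

Take $Q$ and $D$ from Proposition 2.4. Specialize $Q$ to $R_0[w]$ and multiply it by $\Phi(w)$. Let $R=R_0[w_1,\dots,w_q]$ be the universal splitting algebra of the resulting polynomial. It is finite free over $R_0$ and carries an action of $\operatorname{Sym}(q)$.

Form $B$, $S$ and $Y$ from $R$ as in Proposition 3.1. The map $Y\to(\operatorname{Spec}B_0)^{[N]}$ is proper and surjective, and its fibres are the $\operatorname{Sym}(q)$-orbits. So it is enough to construct a homotopy on $Y$ that preserves the $W$ and is equivariant for $\operatorname{Sym}(q)\times\operatorname{Sym}(m)$. We begin with the retraction onto $Y_T$.

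Let $\mathcal G\subseteq B$ consist of $z$, the $z-w_i$, the $W$, and all polynomials in $z,y_1,\dots,y_m$ of degree at most $D$ with coefficients in $\{0,w_1,\dots,w_q\}$. This finite set is stable under the group. Define
$$
\psi:Y_T\to S\times\mathbb R^{\mathcal G},\qquad x\mapsto(x|_R,\tau_{\mathcal G}(x)).
$$

*Claim.* The map $\psi$ is a closed embedding. There is a finite $E'\subseteq R$ such that the fibre of its image over $s\in S$ depends only on $\tau_{E'}(s)$.

*Proof of Claim.* Suppose $\psi(x)=\psi(x')$. Embed $\mathcal H(x)$ and $\mathcal H(x')$ in one large field, compatibly with $R$. By Proposition 3.1, the two points come from points $\xi,\xi'$ of the same $Y_\sigma$, lying above $\eta_{\alpha,r}$ and $\eta_{\alpha',r'}$ in $T_\sigma$.

Both $\alpha$ and $\alpha'$ are among the $\sigma(w_i)$. Comparing the values of $|z-\alpha|$ and $|z-\alpha'|$ gives $r=r'\ge|\alpha-\alpha'|$. So $\xi$ and $\xi'$ lie above the same point, and Proposition 2.4 gives $\xi=\xi'$. Thus $\psi$ is injective.

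It is proper because $Y_T$ is closed, $z\in\mathcal G$, and $B$ is finite over $R[z]$. Hence it is a closed embedding. Finally, the fibre of the image over $s$ is the union of the sets $\Lambda$ of Lemma 2.5, over all $\sigma$ inducing $s$. That lemma shows that these sets coincide, and it supplies $E'$. $\square$ (Claim)

By induction, after enlarging $N$, there is a $\operatorname{Sym}(q)$-equivariant homotopy $H'$ of $S$ preserving $E'$, with the properties in the statement. By the Claim,
$$
(s,\lambda)\mapsto(H'_t(s),\lambda)
$$
defines a homotopy of $Y_T$. It preserves $\mathcal G$, and hence the $W$. It is equivariant, since the group acts on $\mathbb R^{\mathcal G}$ by permuting coordinates. It moves the restriction of a point to $\mathbb Z$ exactly as $H'$ does. Following the retraction onto $Y_T$ by this homotopy completes the induction. $\square$

### 3.1 The ends of a branch

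The finitely many places omitted by Theorem 3.2 need a different argument. Fix generators $a_1,\dots,a_k$ of $A$ and a real number $c>1$, and put
$$
K=\{x\in X^{\mathrm{an}}:|a_i(x)|\le c\text{ for all }i\}.
$$
This set is compact, and we fix a metric on it. We write $K_0$, $K_p$ and so on for its intersections with $X_0$, $X_p$ and so on. From now on every finite set $E$ contains the $a_i$. By compactness, for each $\delta>0$ there is $E$ such that points of $K$ with sufficiently close values of $\tau_E$ are within $\delta$ of each other.

Consider one of the functions
$$
\ell=\log_2|2|\ \text{ on }K_\infty,\qquad \ell=1-|p|\ \text{ on }K_p,\qquad \ell=|p|\ \text{ on }K_p.
$$
We call $Z=\{\ell\le1/2\}$ an *end*, and write $Z_0=\{\ell=0\}$. Thus $Z_0$ is $K_0$ in the first two cases and $K_{\bar p}$ in the third.

**Lemma 3.3.** *Let $Z$ be an end and $E$ a finite set. There are $\eta_0>0$ and a continuous map $\gamma:Z^*\times[0,1]\to\mathbb R^E$, where $Z^*=\{0<\ell<\eta_0\}$, with the following properties. Write $\gamma_x=\gamma(\{x\}\times[0,1])$.*

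1. *We have $\tau_E(x)\in\gamma_x$, and the diameter of $\gamma_x$ tends to $0$ uniformly as $\ell(x)\to0$.*
2. *For each $\theta_0\in(0,1)$ there is a homotopy $F$ of $Z^*$, starting at the identity, such that $\ell(F_tx)\le\ell(x)$, $\ \ell(F_1x)=\theta_0\ell(x)$ and $\gamma_{F_tx}\subseteq\gamma_x$.*

*Proof.* By (1), we may identify $Z\setminus Z_0$ with a subset of $V\times(0,1/2]$. Here $V$ is $X(\mathbb C)/\text{conjugation}$ or $(X_{\mathbb Q_p})^{\mathrm{an}}$, the second coordinate is $\ell$, and $(v,\ell)$ stands for $v^{\varepsilon(\ell)}$ with $\varepsilon$ a definable function.

In the $p$-adic case take $h$ and $\Sigma$ from Fact 1.4. In the archimedean case $V$ is already semialgebraic, and we take $\Sigma=V$ and $h$ constant. Then $h\times\mathrm{id}$ preserves $E$ and $\ell$. It retracts $Z\setminus Z_0$ onto its intersection $\Theta$ with $\Sigma\times(0,1/2]$. Let $\pi$ be the final map of this retraction.

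Realize $\Sigma$ as a bounded semialgebraic set. Embed $\Theta$ in a Euclidean space using the coordinates of $\Sigma$, the map $\tau_E$ and the function $\ell$. The image is bounded and definable. On its closure $\overline\Theta$, both $\tau_E$ and $\ell$ are continuous, being coordinate projections. Triangulate $\overline\Theta$ as in Fact 1.6. Choose $\eta_0\in(0,1/2)$ below all positive values of $\ell$ at vertices.

Let $x\in\overline\Theta$ have $\ell(x)<\eta_0$. Its barycentric coordinates at the vertices with $\ell>0$ have sum at most $\ell(x)/\eta_0<1$. For $\theta\in[0,1]$, define $x_\theta$ by multiplying these coordinates by $\theta$, and rescaling the others by a common factor to restore the sum $1$. Then $x_\theta$ is continuous in $(x,\theta)$, and
$$
x_1=x,\qquad (x_\theta)_{\theta'}=x_{\theta\theta'},\qquad \ell(x_\theta)=\theta\ell(x).
$$
For $\theta>0$ the point stays in its open simplex, so $\Theta$ is preserved. Its displacement tends to $0$ uniformly with $\ell(x)$.

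Put $\gamma(x,\theta)=\tau_E(\pi(x)_\theta)$. Property (1) follows from uniform continuity of $\tau_E$ on $\overline\Theta$. For (2), apply $h\times\mathrm{id}$ and then let $\theta$ run from $1$ to $\theta_0$. The inclusion $\gamma_{F_tx}\subseteq\gamma_x$ follows from $h_1h_t=h_1$ and the identities above. $\square$

These homotopies need not extend to $Z_0$. We obtain one that does by using infinitely many of them, with larger and larger sets $E$.

**Proposition 3.4.** *For every end $Z$ there are $\eta>0$ and a strong deformation retraction of $\{\ell\le\eta\}$ onto $Z_0$, along which $\ell$ does not increase.*

*Proof.* By Lemma 3.3, we can choose $\eta_1>\eta_2>\cdots$ tending to $0$, and $2^{-j}$-homotopies $F^j$ of $\{0<\ell\le\eta_j\}$, as follows. Each $F^j$ starts at the identity, does not increase $\ell$, and ends in $\{\ell\le\eta_{j+1}\}$. This is possible because the choice of $\eta_j$ depends only on the required diameter of the tracks, and not on $\theta_0$.

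Let $\chi_j:[0,1]\to[0,1]$ be continuous, zero near $0$, and equal to $1$ on $[\eta_{j+1},1]$. The map $(x,t)\mapsto F^j(x,t\chi_j(\ell(x)))$ extends continuously by the identity on $Z_0$. It is a $2^{-j}$-homotopy of $\{\ell\le\eta_j\}$ that ends in $\{\ell\le\eta_{j+1}\}$.

Perform these homotopies in succession, using the time interval $[1-2^{1-j},1-2^{-j}]$ for the $j$th. The result converges uniformly as $t\to1$. The limit takes values in $Z_0$, and $Z_0$ is fixed throughout. $\square$

## 4 Local contractibility and homotopy type

We keep the notation of Section 3.1. For $N\ge2$, let $K_{(N)}=K_\infty\cup\bigcup_{p\mid N}K_p$. Then $K$ is the union of the closed sets $K_{(N)}$ and $K^{[N]}$, which meet in $K_0$.

**Theorem 4.1.** *The spaces $K_0$, $K_{\bar p}$, $K_p$, $K_\infty$ and $K$ are ANRs.*

*Proof.* Consider one of $K_0$, $K_{\bar p}$, or $K\cap\{b\le|p|\le1-b\}$ with $0<b<1/2$. For each $E$, Fact 1.4 gives a deformation retraction of this set onto a compact definable set, preserving $E$. In the last case we use the product decomposition (1). The image is a finite polyhedron, and the tracks are arbitrarily small for large $E$. So these sets are ANRs, by Fact 1.5(2).

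It follows that $K\cap\{0<|p|<1\}$ is locally an ANR, and hence an ANR. The same holds for $K_\infty\setminus K_0$, since its pieces $\{b\le\log_2|2|\le1\}$ are compact definable sets. By Proposition 3.4 and Fact 1.5(3), both $K_p$ and $K_\infty$ are ANRs. By Fact 1.5(1), so is every $K_{(N)}$.

Given $\delta>0$, choose $E$ so that the fibres of $\tau_E$ on $K$ have diameter less than $\delta$. Theorem 3.2 gives $N$ and a $\delta$-homotopy of $K^{[N]}$ that ends in $K_0$ and maps $K_0$ into itself. By Fact 1.5(4), its restriction to $K_0$ extends to a $\delta$-homotopy of $K_{(N)}$ starting at the identity. The two homotopies glue to a $\delta$-homotopy of $K$ from the identity to a map into $K_{(N)}$. Fact 1.5(2) now applies. $\square$

To obtain neighbourhoods that are themselves contractible, we need to thicken open subsets of $Z_0$ without changing their homotopy type. The proof of the next lemma is in the appendix.

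**Lemma 4.2.** *Let $Z$ be an end, and let $O\subseteq\mathbb R^E$ be an open set with $\tau_E^{-1}(O)\subseteq K$. Put $\Omega_0=Z_0\cap\tau_E^{-1}(O)$. There is a set $\Omega\subseteq Z\cap\tau_E^{-1}(O)$, open in the corresponding branch of $X^{\mathrm{an}}$, such that $\Omega\cap Z_0=\Omega_0$ and $\Omega_0$ is a strong deformation retract of $\Omega$.*

**Theorem 4.3.** *Let $X$ be a scheme locally of finite type over $\mathbb Z$. Every point of $X^{\mathrm{an}}$ has a basis of contractible open neighbourhoods.*

*Proof.* We may assume that $X$ is affine. The sets in (1) are open in $X^{\mathrm{an}}$. At their points the result follows from triangulation of semialgebraic sets and from Fact 1.4(2).

Let $x$ belong to a fibre $X'$ equal to $X_0$ or to some $X_{\bar p}$, and let $U$ be a neighbourhood of $x$. Choose $c$ with $|a_i(x)|<c$ for all $i$. After shrinking $U$, we may assume that $U=\tau_{E_1}^{-1}(O_1)\subseteq K$ with $O_1$ open.

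By Fact 1.4(2), the point $x$ has a contractible open neighbourhood $\Omega_0\subseteq U\cap X'$ in $X'$ that is a union of fibres of $\tau_E|_{X'}$ for some $E\supseteq E_1$. We may take $E\subseteq A$, by clearing denominators or lifting from $A/pA$. Since $\tau_E$ is proper, $\tau_E(X'\setminus\Omega_0)$ is closed. Intersect its complement with the inverse image of $O_1$ in $\mathbb R^E$. This gives an open set $O$ with
$$
X'\cap\tau_E^{-1}(O)=\Omega_0,\qquad \tau_E^{-1}(O)\subseteq U.
$$

If $X'=X_{\bar p}$, apply Lemma 4.2 to the end $\ell=|p|$. The resulting set is contractible. It is open in $X^{\mathrm{an}}$, because it is open in $X_p$ and contained in the open set $\{|p|<1\}$.

If $X'=X_0$, apply Theorem 3.2 to $E$. The homotopy deforms $\Omega'=X^{[N]}\cap\tau_E^{-1}(O)$ within itself into $\Omega_0$, so $\Omega'$ is contractible. For $v=\infty$ and for each prime $v$ dividing $N$, let $\Omega_v\subseteq X_v$ be given by Lemma 4.2 at the end containing $K_0$. Put
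$$
\Omega=\Omega'\cup\bigcup_v\Omega_v\subseteq U.
$$
The finitely many closed sets $X^{[N]}$ and $X_v$ cover $X^{\mathrm{an}}$, and $\Omega$ meets each in a relatively open set. So $\Omega$ is open. The retractions of the $\Omega_v$ onto $\Omega_0$ glue to a deformation retraction of $\Omega$ onto $\Omega'$. Hence $\Omega$ is contractible. $\square$

**Theorem 4.4.** *Let $X$ be separated and of finite type over $\mathbb Z$. Then $X^{\mathrm{an}}$ is an absolute neighbourhood retract with the homotopy type of a finite simplicial complex. The inclusion $X_0\subseteq X_\infty$ is a homotopy equivalence, and so is $\bigcup_{p\mid N}X_p\subseteq X^{\mathrm{an}}$ for all sufficiently divisible $N$.*

*Proof.* The space $X^{\mathrm{an}}$ is Hausdorff, locally compact and second countable, hence metrizable. It is covered by the interiors of sets $K$ in affine charts, so it is an ANR by Theorem 4.1.

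Suppose first that $X$ is affine. Put
$$
s(x)=\frac{\log c}{\log\max(c,|a_1(x)|,\dots,|a_k(x)|)}\in(0,1].
$$
Then $(x,t)\mapsto x^{1-t+ts(x)}$ is a strong deformation retraction of $X^{\mathrm{an}}$ onto $K$. It preserves $X_0$ and every branch. So we may replace $X^{\mathrm{an}}$ by $K$, which has finite homotopy type by Fact 1.5(6).

On $K_\infty$ let $\ell=\log_2|2|$, and take $\eta$ from Proposition 3.4. Raising each point with $\ell>\eta$ to a power running from $1$ to $\eta/\ell$ retracts $K_\infty$ onto $\{\ell\le\eta\}$. Thus $K_0$ is a strong deformation retract of $K_\infty$.

Apply Theorem 3.2 to $\{a_1,\dots,a_k\}$. Its homotopy preserves each branch, so it also works for every multiple $N$ of the integer that it provides. As in the proof of Theorem 4.1, we obtain a homotopy from the identity of $K$ to a map into $K_{(N)}$, which maps $K_{(N)}$ into itself. So $K_{(N)}\subseteq K$ is a homotopy equivalence. Retracting $K_\infty$ onto $K_0$ finishes the affine case.

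In general, use induction on the number of affine open sets needed to cover $X$. Write $X=U\cup V$, where $V$ is affine and $U$ needs fewer. Since $X$ is separated, $U\cap V$ needs fewer as well. By [Hat, §4.G], the space $X^{\mathrm{an}}$ is homotopy equivalent to the double mapping cylinder of
$$
U^{\mathrm{an}}\leftarrow(U\cap V)^{\mathrm{an}}\to V^{\mathrm{an}},
$$
and the same holds for each subspace in the statement. Double mapping cylinders preserve finite homotopy type and homotopy equivalences. The result follows, for $N$ divisible enough for all three schemes. $\square$

The exceptional primes cannot be discarded, as the following example shows.

**Example 4.5.** Let $A=\{(a,b)\in\mathbb Z^2:a\equiv b\pmod 6\}$. Then $X^{\mathrm{an}}$ consists of two copies of the tree $(\operatorname{Spec}\mathbb Z)^{\mathrm{an}}$, glued at the tips of the branches for $2$ and $3$. It has the homotopy type of a circle, whereas $X_0$ consists of two points.

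## 5 Appendix: proof of Lemma 4.2

Take $\eta_0$ and $\gamma$ from Lemma 3.3, with $\eta_0<1/2$, and define
$$
\Omega=\Omega_0\cup\{x\in Z^*:\gamma_x\subseteq O\}.
$$
This set lies in $\tau_E^{-1}(O)$, because $\tau_E(x)\in\gamma_x$.

For small $\eta>0$, let $\kappa(\eta)$ be the supremum, over $x$ with $0<\ell(x)\le\eta$, of two quantities: the diameter of $\gamma_x$, and the diameter of the image under $\tau_E$ of the track of $x$ in Proposition 3.4. Then $\kappa(\eta)\to0$ as $\eta\to0$. For the first quantity this is Lemma 3.3(1). For the second it follows from compactness, since the retraction fixes $Z_0$. By the definition of $\Omega$, for $x\in Z$,
$$
\ell(x)\le\eta\ \text{ and }\ \operatorname{dist}(\tau_E(x),\mathbb R^E\setminus O)>\kappa(\eta)\quad\Longrightarrow\quad x\in\Omega. \tag{3}
$$

The set $\Omega$ is open in $Z$. At points of $Z^*$ this follows from continuity of $\gamma$ and compactness of $[0,1]$, and at points of $\Omega_0$ it follows from (3). As $\tau_E^{-1}(O)\subseteq K$ and $\eta_0<1/2$, it is open in the branch. By Theorem 4.1, both $\Omega$ and $\Omega_0$ are ANRs. By Fact 1.5(5), it now suffices to deform an arbitrary compact set $\Xi\subseteq\Omega$ into $\Omega_0$, within $\Omega$ and keeping $\Xi\cap\Omega_0$ fixed.

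Let $O'$ be the union of $\tau_E(\Xi)$ and the sets $\gamma_x$ for $x\in\Xi\setminus Z_0$. This set has positive distance from the complement of $O$. Indeed, for small $\ell(x)$ the set $\gamma_x$ is close to the compact set $\tau_E(\Xi)\subseteq O$, and the remaining $\gamma_x$ lie in a compact subset of $O$. Choose $\eta<\eta_0$ so small that Proposition 3.4 applies on $\{\ell\le\eta\}$ and this distance exceeds $2\kappa(\eta)$.

Take $F$ from Lemma 3.3(2) with $\theta_0\eta_0\le\eta$. Let $\chi:[0,1]\to[0,1]$ be continuous, zero near $0$, and equal to $1$ on $[\eta,1]$. The homotopy $F(x,t\chi(\ell(x)))$ extends by the identity on $Z_0$ and moves $\Xi$ into $\{\ell\le\eta\}$. Since $\gamma_{F_tx}\subseteq\gamma_x$, its tracks stay in $\Omega$, and the values of $\tau_E$ along them stay in $O'$.

Finally apply the retraction of Proposition 3.4. It keeps $\ell\le\eta$ and changes $\tau_E$ by at most $\kappa(\eta)$, so by (3) its tracks stay in $\Omega$. It ends in $\Omega\cap Z_0=\Omega_0$. Both homotopies fix $\Omega_0$. $\square$
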